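\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\phi}{\varphi}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\one{\mathbf{1}}
\def\oO{\overline{O}}

\begin{document}
\title{The period of computed orbits of expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a map of the $d$-torus is iterated with rounding to a grid of mesh $1/N$, every orbit ends in a cycle. A prediction from the 1980s says that for chaotic maps these cycles resemble those of a random mapping. We prove it for prevalent expanding maps of class $C^r$, $1<r<2$. Periods have order $N^{d/2}$, and periods, transients and basins obey the limit laws of a random mapping on $N^d/\sigma^2$ points, with an explicit constant $\sigma$.
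\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rounding}

We give $\RR^d$ the maximum norm and write $|x-y|$ for the induced distance on $\T^d$. Let $E_N=(N^{-1}\Z/\Z)^d$. The \emph{discretization} of $f\colon\T^d\to\T^d$ is the map $f_N\colon E_N\to E_N$ obtained by rounding each coordinate of $f(x)$ to the nearest multiple of $1/N$, upwards in case of a tie.

We call $f$ \emph{expanding} if $|Df(x)v|>|v|$ for all $x$ and all $v\ne0$. On the circle this means $|f'|>1$. An expanding map of class $C^r$, $r>1$, has a unique invariant probability density $h$. With $J=|\det Df|$ we set
\begin{equation}\label{eq:sigma}
\sigma_f^2=\int_{\T^d}h(x)^2\Big(1-\frac1{J(x)}\Big)\,dx>0 .
\end{equation}

How long does an orbit of $f_N$ run before it repeats itself? After the numerical work of Levy~\cite{le} and of Beck and Roepstorff~\cite{br}, Grebogi, Ott and Yorke~\cite{goy} argued from the birthday paradox that the answer is $N^{D_2/2}$, where $D_2$ is the correlation dimension of the physical measure. For expanding maps $D_2=d$. Lanford~\cite{la} computed the cycles and basins of a discretized expanding circle map and discussed how to model them; see also~\cite{dkkp}.

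The rigorous results that we know of concern a bounded number of iterations, as $N\to\infty$. Vladimirov~\cite{vl}, Flockermann~\cite{fl} and Guih\'eneuf~\cite{gu} showed that generically the rounding errors equidistribute and the preimages of a point form a branching process. It follows that a generic expanding circle map has $o(N)$ periodic grid points~\cite{gu}. Guih\'eneuf and Monge~\cite{gm1,gm2} found the asymptotic error on the iterates of the uniform measure at a fixed time, and studied longer times numerically. Their papers also survey the subject. We know of no earlier proof of the exponent $d/2$ for typical maps of any class, nor of a limit law.

\subsection{Random mappings}

Consider a map of a finite set into itself, and independent uniform points $y_1,y_2,\dots$. Write down the orbit of $y_1$, stopping just before the first repetition. Continue the list with the orbit of $y_2$, stopping just before the first point already listed, and so on. The entries are numbered from $0$. Let $S_k$ be the length of the list after $k$ orbits, and $I_k$ the number of the entry at which the $k$th orbit runs into the list. Thus the orbit of $y_1$ has a transient of length $I_1$ and period $S_1-I_1$.

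For a uniformly chosen map of a set with $m$ elements, the birthday computation gives convergence in law, as $m\to\infty$,
\begin{equation}\label{eq:limit}
\big(S_k/\sqrt m,\ I_k/S_k\big)_{k\ge1}\longrightarrow\mathbf Z:=(\Theta_k,U_k)_{k\ge1}.
\end{equation}
Here $\Theta_1<\Theta_2<\cdots$ are the points of a Poisson process of intensity $\theta\,d\theta$ on $(0,\infty)$. The $U_k$ are uniform on $[0,1]$, independent of each other and of the $\Theta_k$. The law $\mathbf Z$ is that of Aldous' line-breaking construction~\cite{al2}; see~\cite{ha,al1} for random mappings.

For the map $f_N$ we put
\[
\mathbf Z_N(f)=\big(\sigma_fS_k/N^{d/2},\ I_k/S_k\big)_{k\ge1}.
\]
Once $f$ and $N$ are fixed the cycles of $f_N$ are fixed too, so a limit law requires an average over $N$ or over $f$. We treat both.

\subsection{Statement of the results}

Fix $r\in(1,2)$. We use the notion of ``almost every'' of Hunt, Sauer and Yorke~\cite{hsy}.

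\begin{definition}
A Borel property holds for a \emph{prevalent} $C^r$ expanding map if there is a random function $\omega$, with compactly supported law in $C^r(\T^d,\RR^d)$, such that for every $C^r$ map $g$ of $\T^d$, almost surely $g+\omega$ has the property or is not expanding.
\end{definition}

We use the explicit series~\eqref{eq:omega} for $\omega$. It does not depend on $g$ or on $N$.

\begin{theorem}\label{thm:main}
Let $1<r<2$. A prevalent $C^r$ expanding map $f$ of $\T^d$ has the following property. If $N$ is uniformly distributed in $\{1,\dots,n\}$, then $\mathbf Z_N(f)$ converges in law to $\mathbf Z$ as $n\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:random}
Let $1<r<2$, let $g$ be a $C^r$ expanding map, and let $f=g+\omega$, conditioned to be expanding. Then $\mathbf Z_N(f)$ converges in law to $\mathbf Z$ as $N\to\infty$.
\end{theorem}

Both theorems are proved at the end of Section~\ref{sec:law}. They contain the predicted laws for periods and basins.

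\begin{corollary}\label{cor:period}
In the setting of either theorem, let $y$ be uniform in $E_N$. For $t>0$:
\begin{enumerate}
\item[(i)] the probability that the orbit of $y$ has more than $tN^{d/2}/\sigma_f$ points tends to $e^{-t^2/2}$;
\item[(ii)] the period of the cycle reached by $y$, multiplied by $\sigma_fN^{-d/2}$, converges in law to the density $t\mapsto\int_t^\infty e^{-u^2/2}\,du$;
\item[(iii)] the proportions of $E_N$ attracted by the different cycles, in decreasing order, converge in law to the Poisson--Dirichlet distribution of parameter $1/2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The limits in (i) and (ii) are the laws of $\Theta_1$ and $\Theta_1(1-U_1)$. The point $y_k$ lies in a new basin if $I_k\ge S_{k-1}$, and in the basin of $y_j$ if $S_{j-1}\le I_k<S_j$, $j<k$. So the partition of $y_1,\dots,y_k$ into basins has the same limit law as for uniform random mappings. By Kingman's correspondence~\cite{ki}, convergence of these partitions for all $k$ is equivalent to convergence of the ranked proportions. For uniform random mappings the limit is the distribution in (iii), see~\cite{al1}.
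\end{proof}

\begin{example}
For $C^r$-small perturbations of $x\mapsto2x$ on the circle, $\sigma_f^2$ is close to $1/2$. The limit law in (ii) then corresponds to a period of mean close to $\frac12\sqrt{\pi N}$. For the doubling map itself and $N=2^j$, every orbit falls on the fixed point $0$ within $j$ steps.
\end{example}

If the computed points were independent with density $h$, the constant would be $\int h^2$. The factor $1-1/J$ in~\eqref{eq:sigma} appears because $f_N$ is locally injective: an orbit can join its past only through a different inverse branch.

The restriction $r<2$ is essential to our method, and the problem remains open for $r\ge2$; see Remark~\ref{rem:end}.
\\

Here is the plan of the proof. Its guiding idea is the \emph{long fly property} of Saussol~\cite{sa}. In a rapidly mixing system, a typical orbit does not come back to a small ball around its starting point until a time close to the inverse of the measure of the ball. This is proved there by using mixing on the balls of a net for late returns, and a symbolic coding for early ones.

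We use this property to turn a fixed perturbation into noise. Since $r<2$, a $C^r$ perturbation can contain independent bumps of height much larger than $1/N$ and of width $\delta$ much smaller than $N^{-1/2}$. The time $N^{d/2}$ is then much shorter than $\delta^{-d}$. An orbit with long flights at scale $\delta$ meets new bumps at almost every step, and so behaves like a mixing Markov chain, for which we can compute the closing rate.

Two difficulties arise. A computed orbit is not a typical orbit of $f$, and it mixes only \emph{because} of its long flights. Moreover it does return to old bumps, a number of times that is a power of $N$, and nothing is random during these visits. We therefore prove the long fly property and the mixing together, up to a stopping time, and control the visits by counting orbit segments backwards.

Section~\ref{sec:noise} studies the Markov chain. Section~\ref{sec:flights} establishes the long flights, which is the core of the paper. Section~\ref{sec:law} derives the limit law.

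\section{Unexplored bumps act as noise}\label{sec:noise}

\subsection{The perturbation}

Let $\alpha=r-1$ and fix $\beta\in(r,2)$. Take a smooth function $\phi\colon\RR^d\to[0,1]$, equal to $1$ on $[-1,1]^d$ and supported in $(-2,2)^d$. Set
\begin{equation}\label{eq:omega}
\omega(x)=\sum_{l\ge3}2^{-\beta l}\sum_{b\in E_{2^l}}\xi_{l,b}\,\phi\big(2^l(x-b)\big),
\end{equation}
where the $\xi_{l,b}$ are independent and uniform in $[-1,1]^d$. The term of level $l$ has $C^r$ norm $O(2^{-(\beta-r)l})$. Hence the law of $\omega$ has compact support in $C^r$.

For $1<\lambda<\Lambda$, let $\cG=\cG(\lambda,\Lambda)$ be the set of maps such that $\lambda|v|\le|Df(x)v|\le\Lambda|v|$ and $Df$ has $\alpha$-H\"older constant at most $\Lambda$. Let $\Omega_m$ be the event that the perturbed map lies in $\cG(1+1/m,m)$ whatever the coefficients of the levels $l\ge m$. It depends only on the lower levels. These events increase to the event that the perturbed map is expanding. We work on one of them, and $\cG$ is the corresponding class.

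Fix $\gamma\in(1/2,1/\beta)$. Given a large integer $n$, we consider grids with $n\le N\le3n/2$ and put
\[
l=\lceil\gamma\log_2n\rceil,\qquad\delta=2^{-l},\qquad\eta=\delta^\beta,\qquad M=n^{d/2}.
\]
Each of $1/(n\eta)$, $\eta/\delta$ and $\delta\sqrt n$ is bounded by a negative power of $n$. We freeze all levels except $l$ and write, with a new meaning for $g$,
\begin{equation}\label{eq:f}
f=g+\eta\sum_b\xi_b\phi_b .
\end{equation}
All these maps belong to $\cG$ and are within $C\eta/\delta$ of $g$ in the $C^1$ norm. From now on $h$, $J$ and $\sigma$ refer to $g$. For $z\in\T^d$ we choose a nearest centre $b(z)$, so that $\phi_{b(z)}=1$ on $B(z,\delta/2)$.

The letters $C$ and $c$ denote large and small positive constants, and $\kappa$ denotes a bound of the form $C(\log n)^C$. They may change from line to line, and are uniform in $g\in\cG$.

\subsection{Transfer operators}

Let $\cL_f\psi(y)=\sum_{f(z)=y}\psi(z)/|\det Df(z)|$. The next lemma is standard (compare~\cite{li}); we recall the argument.

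\begin{lemma}\label{lem:transfer}
There is $\vartheta<1$ such that, if $g_1,\dots,g_m\in\cG$ are within $\epsilon$ of $g$ in the $C^1$ norm, then $\cL_{g_m}\cdots\cL_{g_1}1\le C$ and
\[
\Big\|\cL_{g_m}\cdots\cL_{g_1}\psi-h\int\psi\Big\|_\infty\le C\vartheta^m\|\psi\|_{C^\alpha}+Cm\epsilon^\alpha\Big|\int\psi\Big|.
\]
Moreover $\|\log h\|_{C^\alpha}\le C$.
\end{lemma}

\begin{proof}
Let $\mathcal C_H$ be the set of probability densities whose logarithm has $\alpha$-H\"older constant at most $H$. Each operator maps $\mathcal C_H$ into $\mathcal C_{\lambda^{-\alpha}H+C}$. Fix $H$ large. Then $h\in\mathcal C_H$, and the image of any element of $\mathcal C_H$ can be written $1-\vartheta+\vartheta\psi'$ with $\psi'\in\mathcal C_H$, for a fixed $\vartheta<1$. Iterating, the images of two elements of $\mathcal C_H$ differ by at most $C\vartheta^m$. This proves the estimate when $\int\psi=0$. For $\psi=h$, use a telescopic sum and $\|(\cL_{g_i}-\cL_g)h\|_\infty\le C\epsilon^\alpha$.
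\end{proof}

In particular $\sigma_f=\sigma+O(n^{-c})$. We now fix three times of order $\log n$. First take $s=\lfloor c_0\log n\rfloor$, with $c_0$ so small that
\begin{equation}\label{eq:Delta}
\Delta:=\Lambda^{3s}\delta\quad\text{satisfies}\quad M\Delta^d=O(n^{-c}).
\end{equation}
Then take a fixed multiple $\tau$ of $s$ with $\vartheta^\tau+\lambda^{-\tau}\le n^{-d-3}$. Finally take a fixed integer $q$ with $\lambda^{-qs}\le n^{-d}$, and put $L=10q\tau$.

A \emph{path} is a finite sequence of points of one grid. It is a \emph{segment} if each point is the image of the previous one under $f_N$. Its length is its number of steps. A \emph{branch} of depth $m$ at $y$ is a sequence $z=(z_0,\dots,z_m)$ with $z_0=y$ and $g(z_i)=z_{i-1}$. Expansion has three consequences.
\begin{enumerate}
\item[(E1)] Distinct points of $E_N$ at distance at most $\delta$ have distinct images under $f_N$. Indeed their images under $f$ are at least $\lambda/N$ apart.
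\item[(E2)] An $O(\eta)$-pseudo-orbit of $g$ ending at $y$, read backwards, stays within $C\eta$ of a unique branch at $y$. We say that it \emph{follows} this branch. By (E1), at most one segment ending at $y$ follows a given branch.
\item[(E3)] If two segments of length $\tau$, possibly on different grids, stay within $1/(2\Lambda)$ of each other, their first points are within $C_0/n$. Indeed their distances $e_i$ satisfy $e_{i+1}\ge\lambda e_i-1/n$.
\end{enumerate}

\begin{lemma}\label{lem:short}
For $m\ge1$, the sum of $\prod_{i=1}^mJ(z_i)^{-1}$ over all $y\in E_N$ and all branches $z$ at $y$ with $|z_m-y|\le2\Delta$ is at most $C(n\Delta)^d$.
\end{lemma}

\begin{proof}
Let $G$ be a lift of $g$. On $[0,1)^d$ the inverse branches of $g^m$ have the form $y\mapsto G^{-m}(y+p)$ with $p\in\Z^d$. By bounded distortion, the suprema of their Jacobians have a bounded sum. Each map $y\mapsto y-G^{-m}(y+p)$ is bi-Lipschitz, with constants $1\pm\lambda^{-1}$. So it takes values within $2\Delta$ of $\Z^d$ only on a set covered by boundedly many balls of radius $C\Delta$.
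\end{proof}

\subsection{The Markov chain}

Put $\rho=(\eta/n)^{1/2}$. The probability $1/J$ in the next lemma is the one that governs the branching process of~\cite{vl,gu}.

\begin{lemma}\label{lem:step}
Let $y\in E_N$ and $|g(z)-y|\le C\eta$. Fix all coefficients except $\xi_{b(z)}$, and let $\eta\xi_{b(z)}$ be uniform on a cube $Q\subset[-\eta,\eta]^d$ of side at least $\rho$. The probability that $y$ has an $f_N$-preimage in $B(z,\delta/2)$ is $(1+O(n^{-c}))/J(z)$.
\end{lemma}

\begin{proof}
On that ball $f=f_0+\eta\xi_{b(z)}$, where $f_0$ is fixed. By (E1) the probability is the sum of $\PP(f_N(x)=y)$ over the grid points $x$ of the ball. Such a term equals $N^{-d}/\mathrm{vol}(Q)$ if $f_0(x)\in y-Q$, and $0$ otherwise, unless $f_0(x)$ is within $1/N$ of the boundary of $y-Q$. The relevant points are within $C\eta$ of $z$, where $f_0$ has Jacobian $J(z)(1+O(n^{-c}))$. So their number is $N^d\,\mathrm{vol}(Q)J(z)^{-1}(1+O(n^{-c}))$. Those near the boundary form a proportion $O(1/(n\rho))$.
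\end{proof}

Let $(Y_i)$ be the Markov chain on $E_N$ with kernel $p(x,y)=\PP(f_N(x)=y)$. Apply Lemma~\ref{lem:step} at each step, starting from the end. For a branch $z$ of depth $m\le2L$ we get
\begin{equation}\label{eq:markovweight}
\sum_{(x_0,\dots,x_m)\text{ following }z}\ \prod_{i<m}p(x_i,x_{i+1})\le2\prod_{i=1}^mJ(z_i)^{-1}.
\end{equation}
In particular $\sum_xp^m(x,y)\le C$.

\begin{lemma}\label{lem:llt}
For $\tau\le m\le3\tau$ and all $x,y\in E_N$,
\[
p^m(x,y)=(1+O(n^{-c}))\,h(y)N^{-d}.
\]
\end{lemma}

\begin{proof}
Realize step $i$ of the chain with an independent copy $f^{(i)}$ of~\eqref{eq:f}. In $f^{(1)}$, fix all coefficients except that of $b(x)$. Then $Y_1$ is the rounding of a uniform point in a cube $Q$ of side $2\eta$.

Divide $[-\eta,\eta]^d$ into equal cubes of side between $\rho$ and $2\rho$. For $i\ge2$, condition on the cube containing each $\eta\xi_b$ in $f^{(i)}$. Let $g_i$ be the map obtained by using the centres of these cubes, so that $f^{(i)}-g_i=O(\rho)$.

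Let $z$ be a preimage of $y$ under $g_m\circ\dots\circ g_2$. At most one grid point is carried to $y$ by $f_N^{(2)},\dots,f_N^{(m)}$ along the corresponding inverse branch, and it lies within $C\rho$ of $z$. By Lemma~\ref{lem:step} it exists with probability $1+O(n^{-c})$ times the inverse of the Jacobian of $g_m\circ\dots\circ g_2$ at $z$. All points carried to $y$ arise in this way. So the conditional probability that $Y_m=y$ lies between the two numbers
\[
(1+O(n^{-c}))\,(2\eta N)^{-d}\,\cL_{g_m}\cdots\cL_{g_2}\psi^\pm(y),
\]
where $0\le\psi^-\le\psi^+\le1$ are $\rho^{-1}$-Lipschitz and equal to $\one_Q$ outside a $C\rho$-neighbourhood of $\partial Q$. Their integrals are $(2\eta)^d(1+O(\rho/\eta))$. Lemma~\ref{lem:transfer} and the choice of $\tau$ give the result.
\end{proof}

\section{Computed orbits have long flights}\label{sec:flights}

\subsection{The exploration}

Fix an integer $k$ and a constant $A$; all constants may depend on them. For Theorem~\ref{thm:main} we need two grids. Let $N,N'\in[n,3n/2]$ satisfy
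\begin{equation}\label{eq:apart}
|N-N'|\ge(n/\eta)^{1/2}.
\end{equation}
We list $k$ orbits of $f_N$ as in the introduction, and then orbits of $f_{N'}$. This produces a sequence $x_0,x_1,\dots$, described as follows.

Let $\hat x_t$ be the image of $x_{t-1}$ under the discretization on its grid. If $\hat x_t$ is not yet listed for that grid, then $x_t=\hat x_t$. Otherwise the orbit \emph{closes} at time $t$. In that case $t$ is a \emph{start}, and $x_t$ is a new independent uniform point of the appropriate grid. Time $0$ is a start too. We denote the starts by $T_0=0<T_1<\cdots$. (If a starting point is already listed, this differs from the introduction, but that case is included in (a) below.)

The point $x_i$ \emph{exposes} the coefficients of all bumps whose support meets $B(x_i,\delta)$. Let $\cF_t$ be generated by $x_0,\dots,x_{t-1}$ and the coefficients they expose. Given $\cF_t$, the other coefficients are independent and uniform. The point $\hat x_t$ is $\cF_t$-measurable.

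A time $t\ge1$ is \emph{fresh} if $\hat x_t$ is more than $10\delta$ away from $x_0,\dots,x_{t-1}$. Then $x_t=\hat x_t$, and it exposes only new coefficients. Hence:
\begin{enumerate}
\item[(M)] given $\cF_u$, the sequence $\hat x_u,\hat x_{u+1},\dots$ is distributed as the chain $Y$, up to and including the first time that is not fresh.
\end{enumerate}

Let $K$ be a large constant, chosen below. A time $t$ is \emph{bad} in each of the following cases.
\begin{enumerate}
\item[(a)] The point $\hat x_t$ is within $\Delta$ of some $x_i$, $i<t$, and either $t-i\le2L$ or there is a start in $[t-2L,t-1]$. Or else $t$ is a start and $x_t$ is within $\Delta$ of an earlier point.
\item[(b)] The interval $[t-L+1,t]$ contains neither a start nor $\tau$ consecutive fresh times.
\item[(c)] Some ball of radius $\Delta/4$ contains more than $K$ of $x_0,\dots,x_t$.
\end{enumerate}
Let $\zeta$ be the minimum of $T_{2k}$, of $\lfloor AM\rfloor$ and of the first bad time. Note that $\{t\le\zeta\}\in\cF_t$.

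\begin{proposition}\label{pro:flights}
The probability that $\zeta$ is bad is $O(n^{-c})$. The expected number of times $t\le\zeta$ that are not fresh is $O(n^{-c}M)$.
\end{proposition}

The proof occupies the rest of the section.

\subsection{Counting segments backwards}

Let $O$ be a union of boundedly many $O(\eta)$-pseudo-orbits of $g$, with at most $\kappa$ points in each ball of radius $\Delta$. Points are counted with multiplicity. The main example is $O_u=\{x_i:i<u\}$ with $u\le\zeta$. We extend each pseudo-orbit by $2s$ iterates of $g$ and call the result $\oO$. A point of $O$ is \emph{crowded} if it is within $\Delta$ of another point of $\oO$.

Let $V$ be the $20\delta$-neighbourhood of $O$. The \emph{weight} of a branch is
\[
w(z)=\prod_{i\ge1,\ z_i\notin V}J(z_i)^{-1}.
\]
Thus steps in $V$, where we have no randomness, are free of charge. A branch \emph{lands} at depth $i>s$ if $z_i\in V$ and $z_{i-s},\dots,z_{i-1}\notin V$.

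\begin{lemma}\label{lem:weights}
\emph{(i)} For $0\le j\le q$ and any $y$, the branches at $y$ of depth at most $2L$ with at least $j$ landings have total weight at most $\kappa\lambda^{-js}$.

\emph{(ii)} Let $y\in O$ be a point that is not crowded and has a predecessor $y^-$ in $O$. If a branch at $y$ has $|z_1-y^-|>\delta/4$ and $z_i\in V$ for some $i\ge1$, then it has a landing.
\end{lemma}

\begin{proof}
Let $z$ be a branch at any point $y$, and suppose that $z_i$ is within $20\delta$ of $x\in O$, with $i\le s+1$. Then the $i$th successor of $x$ in $\oO$ is within $C\Lambda^i\delta\le\Delta$ of $y$. Distinct preimages of $y$ under $g^i$ are at least $c\Lambda^{-i}$ apart, which is much more than $\delta$. Therefore
\begin{equation}\label{eq:few}
\#\big(g^{-i}\{y\}\cap V\big)\le\kappa\qquad(1\le i\le s+1).
\end{equation}
Classify the branches of depth at most $s$ by their deepest point in $V$. The part up to that point has weight at most $1$. The possible continuations have total weight at most $C$ at each depth, since $\cL_g^m1\le C$. By~\eqref{eq:few} the total weight is at most $\kappa$. As $L/s$ is a constant, concatenation gives (i) for $j=0$.

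In general, choose the depths of $j$ landings, in at most $(2L)^j$ ways. The stretches $z_{i-s},\dots,z_i$ are disjoint. Given $z_{i-s-1}$, there are at most $\kappa$ choices for such a stretch by~\eqref{eq:few}, each of weight at most $\lambda^{-s}$. The remaining parts are bounded by the case $j=0$.

For (ii), let $i\ge1$ be minimal with $z_i\in V$. If $i>s$ we have a landing. Otherwise the $i$th successor of the point $x$ above is $y$ itself, because $y$ is not crowded. Then $y^-$ is within $\Delta$ of $z_1$. Since $g(y^-)=g(z_1)+O(\eta)$, it is within $C\eta$ of $z_1$, contrary to the assumption.
\end{proof}

Call a path \emph{separated} if its points, except possibly the last, are more than $\Delta$ apart.

\begin{lemma}\label{lem:count}
Condition on $\cF_u$, with $u\le\zeta$, and take $O=O_u$.

\emph{(i)} A branch $z$ of depth at most $2L$ at a grid point $y$ is followed by a separated segment ending at $y$ with probability at most $2w(z)$.

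\emph{(ii)} Let $\Gamma$ be a family of paths, and let $\nu(\Gamma)$ be the expected number of its members that are separated segments. The expected number of separated segments of length at most $2L$ containing a member of $\Gamma$ is at most $\kappa\nu(\Gamma)$.
\end{lemma}

\begin{proof}
(i) We may assume that $z_1,z_2,\dots$ are at least $\Delta/2$ apart, as otherwise the probability is zero. Look for the successive preimages of $y$ along $z$. If $z_i\notin V$, the coefficient of $b(z_i)$ is not exposed, and has played no role in the previous steps of this search. By Lemma~\ref{lem:step}, step $i$ succeeds with conditional probability $(1+O(n^{-c}))/J(z_i)$. We bound the other steps by $1$.

(ii) Fix a member of $\Gamma$ and its position in the segment. The part after it is determined by $f$. The part before it involves different bumps, by separation, so the two events are independent. By (i) and Lemma~\ref{lem:weights}, the expected number of possible parts before it is at most $\kappa$.
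\end{proof}

The next lemma expresses mixing: up to a factor $\kappa$, the recent past of the orbit looks like a segment started at a uniform point. For $u\le0$ we let $\cF_u$ be trivial and $O_u$ empty.

\begin{lemma}\label{lem:renewal}
Let $0\le m\le L$ and $u=t-m-L$. Let $\Gamma$ be an $\cF_u$-measurable family of paths. Consider the event that $t\le\zeta$ and that a member of $\Gamma$ occurs in the last $m$ steps of the current orbit $(\dots,x_{t-1},\hat x_t)$. Given $\cF_u$, this event has probability at most $\kappa n^{-d}\nu(\Gamma)$.
\end{lemma}

\begin{proof}
There are two cases, since (b) has not occurred before $t$. Either the current orbit started at a time $v\ge u$. Or it started earlier and there is $v\in[u+\tau,t-m]$ such that $v-\tau,\dots,v-1$ are fresh. Since (a) has not occurred, the segment $\pi$ of the current orbit from time $v$ to time $t$ is separated. It contains a member of $\Gamma$. In the second case its points, except possibly the last, are also more than $\Delta$ away from $x_{v-\tau},\dots,x_{v-1}$.

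Fix $v$ and $\pi$. In the first case the starting point is independent of $f$ and of the past. So the probability is at most $n^{-d}\PP(\pi\text{ is a segment}\mid\cF_u)$.

In the second case, condition on $\cF_{v-\tau}$ and fix also the $\tau$ fresh points. Their steps involve disjoint sets of unexposed bumps, none of which is involved in the steps of $\pi$. The probability is therefore a product of $\tau$ values of $p$, times $\PP(\pi\text{ is a segment}\mid\cF_{v-\tau})$. By Lemma~\ref{lem:llt} these products add up to at most $Cn^{-d}$.

Take the expectation given $\cF_u$, sum over $v$ and $\pi$, and apply Lemma~\ref{lem:count}(ii).
\end{proof}

With $m=0$ we obtain, for every grid point $y$,
\begin{equation}\label{eq:density}
\PP(t\le\zeta,\ \hat x_t=y\mid\cF_{t-L})\le\kappa n^{-d}.
\end{equation}
The same holds for $x_t$, since starting points are uniform. Before $\zeta$, two points within $\Delta$ of each other have indices more than $2L$ apart. Also $\oO_u\setminus O_u$ has at most $\kappa$ points. So~\eqref{eq:density} and~\eqref{eq:Delta} give, for every $u$,
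\begin{equation}\label{eq:crowded}
\EE\big[\one_{u\le\zeta}\,\#\{\text{crowded points of }O_u\}\big]\le\kappa M^2\Delta^d+\kappa=O(n^{-c}M).
\end{equation}

\subsection{Leaving the explored region}

A new orbit could run alongside an old one, a few grid steps away. We first show that this does not last. Say that $j$ is \emph{accompanied} if the times $j,\dots,j+\tau$ are fresh and some other segment, on either grid, stays within $C_0/n$ of $x_j,\dots,x_{j+\tau}$.

\begin{lemma}\label{lem:parallel}
Each time $j$ is accompanied with probability $O(n^{-c})$.
\end{lemma}

\begin{proof}
There are boundedly many candidates for the first point of the other segment. Fix one, and let $e_i$ be $n$ times the vector from $x_{j+i}$ to its $i$th iterate. Suppose that $j+i$ is fresh and $|e_i|\le C_0$, and condition on $\cF_{j+i}$.

The images of both points under $f$ are translated by the same new vector $\eta\xi_b$, which is uniform on a cube of side $2\eta$. So both rounding errors have mean $o(1/n)$. Consequently $\EE e_{i+1}=Dg(x_{j+i})e_i+o(1)$, and $\EE|e_{i+1}|\ge\lambda|e_i|-o(1)$.

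We also have $\EE|e_{i+1}|\ge c$. If the grids are the same, this follows from (E1). Otherwise, suppose for instance that $x_{j+i}\in E_N$. The first coordinate of its image is $a/N$, with $a$ nearly uniform among at least $n\eta$ consecutive integers. Put $\theta=(N'-N)/N$. By~\eqref{eq:apart}, $|\theta|\le1/2$ and $|\theta|n\eta\to\infty$. Thus $a\theta$ is at least $1/8$ away from $\Z$ with probability at least $c$. In that case the image is at least $1/(8N')$ away from $E_{N'}$.

The two bounds together give $\EE|e_{i+1}|\ge|e_i|+c$, and the increments are bounded. By Azuma's inequality, $|e_i|$ stays below $C_0$ during $\tau$ fresh steps with probability at most $Ce^{-c\tau}$.
\end{proof}

Put $\delta_1=30\Lambda^s\delta$. Given $O_u$, call a path \emph{confined} if it has length $2\tau$, stays within $\delta_1$ of $\oO_u$, and avoids the points of $O_u$ listed for its own grid.

\begin{lemma}\label{lem:confined}
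The expected number of confined segments, counted on the event $u\le\zeta$, is $O(n^{-c}M)$.
\end{lemma}

\begin{proof}
We code a confined segment by points of $\oO_u$ within $\delta_1$ of its positions at the times $0,s,2s,\dots,\tau$. Each symbol is within $\Delta$ of the image of the previous one under $g^s$, so there are at most $\kappa$ choices for it. By (E3), boundedly many segments share a code. As $\tau/s$ is a constant, at most $\kappa$ confined segments begin within $\delta_1$ of a given point of $\oO_u$.

Call $x_j$ regular if $j+2\tau<u$ and none of $x_j,\dots,x_{j+2\tau}$ is crowded or a starting point. By~\eqref{eq:crowded}, the expected number of the other points of $\oO_u$ is $O(n^{-c}M)$.

Suppose that a confined segment begins within $\delta_1$ of a regular point $x_j$. By induction its $i$th point is within $\delta_1$ of $x_{j+i}$, since no other point of $\oO_u$ is close enough. By (E3), $j$ is accompanied. Lemma~\ref{lem:parallel} finishes the proof.
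\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:flights}]
We bound the probability of each of (a), (b), (c) at time $\zeta$.

(a) Consider a start $v\le\zeta$ and condition on $\cF_v$. By Lemmas~\ref{lem:weights} and~\ref{lem:count}, the expected number of separated segments of length at most $2L$ that end within $\Delta$ of $O_v$ is at most $\kappa M(n\Delta)^d$. Since $x_v$ is uniform, an early approach to a previous orbit has probability at most $\kappa M\Delta^d$. There are at most $2k+1$ starts.

There remains the case where $x_i$ is in the current orbit and $t-i\le2L$. If $t-i>L$, then~\eqref{eq:density} bounds the probability by $\kappa\Delta^d$ for each $t$. If $t-i\le L$, apply Lemma~\ref{lem:renewal} to the family of paths of length between $1$ and $L$ whose endpoints are within $\Delta$. This family is not random. By Lemma~\ref{lem:count}(i) with $O$ empty and by Lemma~\ref{lem:short}, $\EE\nu(\Gamma)\le\kappa(n\Delta)^d$. So we get $\kappa\Delta^d$ again. The sum over $t\le AM$ is $O(n^{-c})$ by~\eqref{eq:Delta}.

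(b) Suppose that (b) holds at $t\le\zeta$ and (a) does not. Put $O=O_{t-2L}$. At each time of $[t-L+1,t]$ that is not fresh, the orbit is within $10\delta$ of $O$. So the branch followed by $x_{t-L+1},\dots,x_t$ does not have $\tau$ consecutive points $z_i$, $i\ge1$, outside $V$.

Suppose that it has fewer than $q$ landings. Remove the gaps preceding the landings and the gaps at both ends. This leaves at most $q$ runs, one of which is longer than $2\tau$. Each point of that run comes at most $s$ steps after a point of $V$. Hence the orbit contains a confined segment.

Now apply Lemma~\ref{lem:renewal} with $m=L$ to two families. For the paths that follow a branch with at least $q$ landings, $\nu(\Gamma)\le\kappa n^d\lambda^{-qs}\le\kappa$. For the confined paths, Lemma~\ref{lem:confined} gives $\EE\nu(\Gamma)=O(n^{-c}M)$. The probability is $O(n^{-d-c}M)$ for each $t$, and $M^2=n^d$.

(c) Take a family of $O(n^d)$ balls of radius $\Delta/2$ such that every ball of radius $\Delta/4$ lies in one of them. If (a) has not occurred, successive visits to one of these balls are more than $2L$ apart. By~\eqref{eq:density} the probability of (c) is at most $Cn^d(\kappa M\Delta^d)^{K+1}$. The exponent in~\eqref{eq:Delta} does not depend on $K$, so this is at most $1/n$ for a suitable $K$.

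Finally, if $t\le\zeta$ is positive and not fresh, then it is bad or $\hat x_t$ is within $10\delta$ of $O_{t-L}$. By~\eqref{eq:density} the latter has probability at most $\kappa M\delta^d$.
\end{proof}

\section{Long flights imply the random mapping law}\label{sec:law}

\subsection{The closing rate}

For $j<t-3\tau$, with $x_j$ listed for the same grid as $x_{t-3\tau-1}$, let $C_{t,j}$ be the event that $t-3\tau\le\zeta$, the times $t-3\tau,\dots,t-1$ are fresh, and $\hat x_t=x_j$. Put
\[
\psi_j=h(x_j)-\frac{h(x_{j-1})}{J(x_{j-1})}
\]
if $j$ is not a start, and $\psi_j=0$ otherwise. In this section $N$ denotes the order of the current grid.

\begin{lemma}\label{lem:rate}
\emph{(i)} With probability $1-O(n^{-c})$, every closing at a time $t\le\zeta$ occurs through one of the events $C_{t,j}$.

\emph{(ii)} We have
\[
\EE\sum_{t\le AM}\one_{t-3\tau\le\zeta}\sum_j\big|\PP(C_{t,j}\mid\cF_{t-3\tau})-\psi_jN^{-d}\big|=O(n^{-c}).
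\]
\end{lemma}

\begin{proof}
(i) By Proposition~\ref{pro:flights} we may assume that $t$ is not bad. Put $O=O_{t-3\tau-L}$. If none of the $C_{t,j}$ occurs, the last $3\tau$ steps of the orbit pass within $10\delta$ of $O$, and then end at a point $x_j\in O$. If $j$ is not a start, then $x_{t-1}\ne x_{j-1}$, so $|x_{t-1}-x_{j-1}|>\delta$ by (E1).

Let $\Gamma$ be the family of such paths. If $x_j$ is neither crowded nor a starting point, they follow a branch with a landing, by Lemma~\ref{lem:weights}(ii). Hence
\[
\nu(\Gamma)\le\kappa\big(M\lambda^{-s}+\#\{\text{crowded points}\}+1\big).
\]
Use Lemma~\ref{lem:renewal} and~\eqref{eq:crowded}, and sum over $t$.

(ii) Condition on $\cF_{t-3\tau}$, put $O=O_{t-3\tau}$, and start the chain $Y$ from $\hat x_{t-3\tau}$. Call $Y_i$ fresh if it is more than $10\delta$ away from $O$ and from $Y_0,\dots,Y_{i-1}$. By (M), the probability of $C_{t,j}$ is the probability that $Y_0,\dots,Y_{3\tau-1}$ are fresh and $Y_{3\tau}=x_j$.

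This is at most $Cn^{-d}$, so the starts $j$ are negligible. For the other $j$ the event is contained in
\[
D_j=\{Y_{3\tau}=x_j,\ |Y_{3\tau-1}-x_{j-1}|\ge\delta/2\}.
\]
Lemmas~\ref{lem:llt} and~\ref{lem:step} give $\PP(D_j)=N^{-d}(\psi_j+O(n^{-c}))$. It remains to bound the probability that $D_j$ occurs and some $Y_i$, $i<3\tau$, is not fresh. There are three cases.

First, $Y_0,\dots,Y_{2\tau}$ are not all fresh. Call the probability of this $q_t$. By Lemma~\ref{lem:llt} the contribution is at most $Cn^{-d}q_t$. By (M) and Proposition~\ref{pro:flights}, $\sum_t\EE[\one_{t-3\tau\le\zeta}\,q_t]=O(n^{-c}M)$.

Second, some $Y_i$ with $2\tau<i<3\tau$ is within $10\delta$ of $O'=O\cup\{Y_0,\dots,Y_\tau\}$. Given $Y_0,\dots,Y_\tau$, the law of $Y_{2\tau}$ is bounded by $Cn^{-d}$. Apply~\eqref{eq:markovweight} and Lemma~\ref{lem:weights} to $O'$. The contribution is at most $\kappa n^{-d}\lambda^{-s}$, or $\kappa n^{-d}$ if $x_j$ is crowded in $O'$. Passing from $O$ to $O'$ adds at most $\kappa$ crowded points, so~\eqref{eq:crowded} applies.

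Third, two of $Y_\tau,\dots,Y_{3\tau-1}$ are within $10\delta$. The law of $Y_\tau$ is bounded by $Cn^{-d}$, so the contribution is at most $Cn^{-d}a(x_j)$. Here $a(y)$ is the sum of the products of $p$ over the paths of length $2\tau$ that end at $y$ and contain two such points. By~\eqref{eq:markovweight} and Lemma~\ref{lem:short}, $\sum_ya(y)\le\kappa(n\Delta)^d$. By~\eqref{eq:density}, $\EE[\one_{j\le\zeta}\,a(x_j)]\le\kappa\Delta^d$.

In each case the sum over $t$ and $j$ has expectation $O(M^2n^{-d-c})=O(n^{-c})$.
\end{proof}

\begin{lemma}\label{lem:lln}
We have $\EE\max_{t\le\zeta}\big|\sum_{j<t}(\psi_j-\sigma^2)\big|=O(n^{-c}M)$.
\end{lemma}

\begin{proof}
Up to a bounded error we may replace $\psi_j$ by $\chi(x_j)$, where $\chi=h(1-1/J)$. Note that $\int\chi h=\sigma^2$. Put $X_j=\one_{j-\tau\le\zeta}(\chi(x_j)-\sigma^2)$.

By (M) and Lemma~\ref{lem:llt}, $|\EE[X_j\mid\cF_{j-\tau}]|$ is at most $O(n^{-c})$, plus $C$ times the conditional probability that $j-\tau\le\zeta$ and the times $j-\tau,\dots,j$ are not all fresh. By Proposition~\ref{pro:flights}, the sum of these bounds has expectation $O(n^{-c}M)$.

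In each residue class modulo $\tau+1$, the variables $X_j-\EE[X_j\mid\cF_{j-\tau}]$ are bounded martingale differences. By Doob's inequality they contribute at most $\kappa\sqrt M$.
\end{proof}

\subsection{The limit law}

We use test functions of the form
\[
\Phi\big((\theta_i,u_i)_i\big)=\prod_{i=1}^k\phi_i(\theta_i)\one_{u_i\le v_i},
\]
where $v_i\in[0,1]$ and the $\phi_i$ are Lipschitz with compact support in $[0,\infty)$. Let $\Phi_N(f)$ be the average of $\Phi(\mathbf Z_N(f))$ over the starting points, and let $\Phi_\infty=\EE\Phi(\mathbf Z)$.

\begin{proposition}\label{pro:moments}
For $f$ as in~\eqref{eq:f} and $N,N'\in[n,3n/2]$ satisfying~\eqref{eq:apart},
\[
\EE\Phi_N(f)=\Phi_\infty+O(n^{-c}),\qquad\EE\big[\Phi_N(f)\Phi_{N'}(f)\big]=\Phi_\infty^2+O(n^{-c}).
\]
\end{proposition}

\begin{proof}
We may replace $\sigma_f$ by $\sigma$. Choose $A$ so large that the product of the test functions for the two grids vanishes unless $T_{2k}\le AM/2$.

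Consider the orbit listed between $T_{i-1}$ and $T_i$, with $i\le2k$. Let $t_*\in\{0,T_k\}$ be the time at which the exploration of its grid began, and put $\theta(t)=\sigma(t-t_*)N^{-d/2}$. If the orbit closes at the point $x_j$, put $U=(j-t_*)/(T_i-t_*)$.

Let $(a_t)$ be bounded $\cF_{T_{i-1}}$-measurable variables, vanishing for $t>AM$. We claim that
\begin{equation}\label{eq:comp}
\EE\big[a_{T_i}\one_{U\le v}\big]=v\,\EE\sum_{T_{i-1}<t\le T_i}a_t\,\frac{\sigma^2(t-t_*)}{N^d}+O(n^{-c}).
\end{equation}
Indeed, by Proposition~\ref{pro:flights} and Lemma~\ref{lem:rate}(i), the left side is within $O(n^{-c})$ of
\[
\EE\sum_ta_t\,\one_{T_{i-1}<t-3\tau<T_i}\sum_{t_*\le j\le t_*+v(t-t_*)}\one_{C_{t,j}}.
\]
The factor before the inner sum is $\cF_{t-3\tau}$-measurable. So Lemma~\ref{lem:rate}(ii) lets us replace $\one_{C_{t,j}}$ by $\one_{t-3\tau\le\zeta}\psi_jN^{-d}$, and Lemma~\ref{lem:lln} lets us replace $\psi_j$ by $\sigma^2$. Removing the shifts by $3\tau$ costs $\kappa/M$. Removing the condition on $\zeta$ costs $O(n^{-c})$, by Proposition~\ref{pro:flights}. This proves~\eqref{eq:comp}.

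Let $\phi$ be Lipschitz with compact support, and set
\[
\Psi(a)=\int_a^\infty\phi(\theta)\,\theta\,e^{(a^2-\theta^2)/2}\,d\theta .
\]
This is the conditional mean of $\phi(\Theta_i)$ given $\Theta_{i-1}=a$. It is again Lipschitz with compact support, and $\Psi'(a)=a(\Psi-\phi)(a)$. Therefore
\[
\Psi(\theta(T_i))-\Psi(\theta(T_{i-1}))=\sum_{T_{i-1}<t\le T_i}(\Psi-\phi)(\theta(t))\,\frac{\sigma^2(t-t_*)}{N^d}+O(1/M).
\]
Let $W$ be the product of the factors of the test functions that concern the previous orbits. It is bounded and $\cF_{T_{i-1}}$-measurable. Multiply the last identity by $W$, and use~\eqref{eq:comp} with $v=1$ and $a_t=W(\Psi-\phi)(\theta(t))$. The terms $\Psi(\theta(T_i))$ cancel, leaving
\[
\EE\big[W\phi(\theta(T_i))\big]=\EE\big[W\Psi(\theta(T_{i-1}))\big]+O(n^{-c}).
\]
By~\eqref{eq:comp} again, inserting $\one_{U\le v}$ on the left multiplies the result by $v$, up to $O(n^{-c})$.

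We now integrate out the orbits one at a time, beginning with the last. For the first orbit of each grid $\theta(T_{i-1})=0$, so the factor obtained is a constant. Starting from $i=k$ gives the first formula. Starting from $i=2k$ gives the second.
\end{proof}

Countably many of the functions $\Phi$ suffice to test convergence in law to $\mathbf Z$, and the two theorems follow.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Apply the first formula of Proposition~\ref{pro:moments} with $n=N$, and integrate over the frozen levels. We get $\EE[(\Phi_N(f)-\Phi_\infty)\one_{\Omega_m}]\to0$ for each $m$. The events $\Omega_m$ increase to the event that $f$ is expanding, which has positive probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be the sum of any $C^r$ map and of $\omega$. Fix $\Phi$, $m$ and a rational $\epsilon\in(0,1/3)$. Put $n_j=\lfloor(1+\epsilon)^j\rfloor$, and let $B_j$ be the average of $\Phi_N(f)-\Phi_\infty$ over $n_j\le N<n_{j+1}$.

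With $n=n_j$, the pairs $N,N'$ in this range that violate~\eqref{eq:apart} form a proportion $O((n\eta)^{-1/2})$. Proposition~\ref{pro:moments} thus gives $\EE[B_j^2\one_{\Omega_m}]=O(n_j^{-c})$, which is summable in $j$. Hence $B_j\to0$ almost surely on $\Omega_m$. It follows that
\[
\limsup_{n\to\infty}\Big|\frac1n\sum_{N\le n}\Phi_N(f)-\Phi_\infty\Big|\le C\epsilon .
\]
Let $\epsilon\to0$ and $m\to\infty$, and let $\Phi$ run through a countable determining family. The resulting property of $f$ is Borel, and it holds almost surely when $f$ is expanding.
\end{proof}

\begin{remark}\label{rem:end}
(i) The estimates are uniform in the frozen part of the map. So Theorem~\ref{thm:random} also holds when $g$ is random and independent of $\omega$.

(ii) The assumption $r<2$ was used only to find bumps with $\eta\gg1/N$ and $\delta\ll N^{-1/2}$. For $r\ge2$ there are none: every bump that is high enough to randomize the rounding is so wide that an orbit of length $N^{d/2}$ is expected to revisit it. We expect the same limit law in that range, and in particular for $C^\infty$ maps, but we do not prove it. The prediction of~\cite{goy} for attractors with $D_2<d$ is not addressed here either.
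\end{remark}

\end{document}
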